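\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\enspace}
\begin{document}

\begin{center}
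{\LARGE\bfseries Cutoff and the sharp logarithmic Sobolev constant\\[3pt]
for the torus shuffle\par}
\vspace{10pt}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In the torus shuffle, a random row or column of an $n\times n$ array of
cards is repeatedly rotated by one site. Shang recently showed that the
half-lazy chain mixes in order $n^3\log n$ steps and has logarithmic
Sobolev constant of order $n^{-3}$. We determine both constants. The
chain has cutoff at time $(2/\pi^2)n^3\log n$, with a window of order
$n^3$ and a Gaussian profile. The shuffle without holding, originally
proposed by Diaconis, has the same profile at half this time. For large
$n$ the spectral gap equals the gap $\gamma$ of one card. The
logarithmic Sobolev constant is asymptotic to the one-card value
$\gamma/2$, but strictly smaller. The main tool transfers entropy
inequalities from the circle to the whole board, with a relative loss
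that is a negative power of $n$.

\medskip
\noindent\emph{2020 Mathematics Subject Classification}: Primary 60J10;
Secondary 60B15, 39B62.

\noindent\emph{Keywords}: card shuffling, cutoff, limit profile,
logarithmic Sobolev inequality, torus shuffle.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Deal $n^2$ labeled cards onto the discrete torus of side $n$, and call
its rows and columns \emph{lines}. The \emph{torus shuffle} picks a line
and a direction at random and advances every card of that line by one
site. Diaconis conjectured that the mixing time has order $n^3\log n$
\cite[Ch.~4, \S G, Problem~4]{diaconis}. For the half-lazy chain,
Blumberg, Morris and Senda proved the bound $O(n^3\log^3n)$ \cite{bms}.
Shang then proved the conjectured order, together with a logarithmic
Sobolev inequality of order $n^{-3}$ \cite{shang}. The constants in
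\cite{shang} are not explicit, so they do not decide whether there is a
cutoff, and the mixing bound there does not cover the chain without
holding.

We show that the cards mix as if they moved independently. The cutoff
time, the window and the profile are those of $n^2$ independent walkers.
So are the spectral gap and, to first order, the logarithmic Sobolev
constant.

\subsection{Model and main results}\label{subsec:model}

Put $V=(\mathbb Z/n\mathbb Z)^2$ and $N=n^2$. A \emph{board} $x$ assigns
sites $x(i)=(u_i(x),v_i(x))$ bijectively to the $N$ labels $i$. Let
$\widetilde P$ be the kernel that applies one of the $4n$ signed unit
rotations uniformly at random, and let $P=(I+\widetilde P)/2$. The
rotations generate a group $G_n$, which is $S_N$ for even $n$ and $A_N$
for odd $n$ \cite[Proposition~1.3]{shang}. We fix an initial board $x_0$
and write $\pi$ for the uniform law on $G_nx_0$. Set
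\[
 \alpha(P)=\inf_{\Ent_\pi(f^2)>0}
 \frac{\langle f,(I-P)f\rangle_\pi}{\Ent_\pi(f^2)},\qquad
 \gamma=\frac{1-\cos(2\pi/n)}{4n}=\frac{\pi^2}{2n^3}\bigl(1+O(n^{-2})\bigr),
\]
where $\Ent_\pi(h)=\E_\pi[h\log h]-\E_\pi[h]\log\E_\pi[h]$. The number
$\gamma$ is the spectral gap of a single card under $P$. Let
$\tmix^P(\delta)$ be the first time at which the total variation
distance to $\pi$ is at most $\delta$, and let $\Phi$ be the standard
normal distribution function. The profile is governed by the statistic
\[
 F(x)=F_{x_0}(x)=\frac1n\sum_{i=1}^N\Bigl[
 \cos\frac{2\pi(u_i(x)-u_i(x_0))}n+\cos\frac{2\pi(v_i(x)-v_i(x_0))}n\Bigr].
\]

\begin{theorem}\label{thm:cutoff}
Fix $s\in\mathbb R$, put $\sigma=2e^{-s}$, and let $t=t_n$ be integers
with $\gamma t=\log n+s+o(1)$. As $n\to\infty$,
\begin{equation}\label{eq:profile}
 \Bigl\|\frac{P^t(x_0,\cdot)}{\pi}-e^{\sigma F-\sigma^2/2}\Bigr\|_{L^2(\pi)}
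 \longrightarrow0,\qquad
 \|P^t(x_0,\cdot)-\pi\|_{\rm TV}\longrightarrow2\Phi(e^{-s})-1 .
\end{equation}
In particular, for every $\delta\in(0,1)$,
\[
 \tmix^P(\delta)=\frac{2n^3}{\pi^2}
 \Bigl(\log n-\log\Phi^{-1}\Bigl(\frac{1+\delta}2\Bigr)+o(1)\Bigr).
\]
The limits \eqref{eq:profile} also hold for $\widetilde P$ when
$2\gamma t=\log n+s+o(1)$. In that case, for even $n$, the law $\pi$ is
replaced by the uniform law on the boards of the parity reached after
$t$ moves.
\end{theorem}

At twice the cutoff time we can estimate every transition probability.

\begin{corollary}\label{cor:pointwise}
If $\gamma t=2\log n+s+o(1)$, then uniformly in $x\in G_nx_0$,
\[
 P^t(x_0,x)/\pi(x)=\exp\bigl(2e^{-s}F(x)/n\bigr)+o(1).
\]
The separation distance tends to $1-\exp(-4e^{-s})$, and
$\max_x|P^t(x_0,x)/\pi(x)-1|$ tends to $\exp(4e^{-s})-1$.
\end{corollary}

\begin{theorem}\label{thm:lsi}
There is an absolute $C$ such that, for all sufficiently large $n$, the
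spectral gap of $P$ is exactly $\gamma$ and
\[
 \bigl(1-Cn^{-1/800}\bigr)\frac\gamma2\le\alpha(P)<\frac\gamma2 .
\]
In particular $\alpha(P)\sim\pi^2/(4n^3)$.
\end{theorem}

\begin{remark}
For $n\ge4$ a single card has logarithmic Sobolev constant exactly
$\gamma/2$, by the theorem of Frank and Ivanisvili on cycles \cite{fi}
and tensorization. Thus the exact reduction to one card holds for the
gap and fails for $\alpha(P)$. We have not optimized the exponent
$1/800$, and we do not determine the order of $1-2\alpha(P)/\gamma$.
\end{remark}

\subsection{Related work}\label{subsec:related}

\paragraph{The model.}
The closest work is Shang's \cite{shang}. We use its two comparison
theorems, stated in Subsection~\ref{subsec:notation}, to discard a
sparse set of sites, where a loss of a constant factor is harmless. Our
Lemma~\ref{loc:cross} adapts the commutators with random signs from the
proof of \cite[Lemma~4.3]{shang}. The statistic $F$ is a variant of the
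eigenfunction used there, following Wilson \cite{wilson}, for the lower
bound.

\paragraph{Cutoff for diffusive systems.}
Lacoin proved cutoff for adjacent transpositions on a path
\cite{lacoin} and found the Gaussian profile for exclusion on a cycle
\cite{lacoinprofile}. Defant proved cutoff for adjacent transpositions
on a cycle \cite{defant}. For exclusion on tori of higher dimension,
Chen obtained the profile and identified the density with an
exponential tilt \cite{chen}, and Hermon, Kozma and Salez proved cutoff
in greater generality \cite{hks}. Jiang found the profile of the
Rudvalis shuffle \cite{jiang}. The arguments in \cite{hks,jiang} rely on
the octopus inequality, with which Caputo, Liggett and Richthammer
showed that an interchange process has the gap of one card \cite{clr}.
That inequality concerns transpositions, whereas our moves are cycles of
length $n$.

\paragraph{Entropy methods.}
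Exposing one site at a time is the martingale method of Lu and Yau
\cite{luyau}, and exposure in random order is central in \cite{defant}.
Averaging over mesoscopic boxes goes back to \cite{gpv}.
Lemma~\ref{lem:hydro} is a form of Yau's relative entropy method
\cite{yau}. The passage from logarithmic Sobolev inequalities to $L^2$
mixing follows \cite{gross,dsc}. Identifying the density by showing that
one statistic exhausts an upper bound on a divergence is done in
\cite{jiang} for the chi-square divergence. We do it for entropy.

\subsection{Outline of the proof}\label{subsec:outline}

We measure time diffusively, by putting
\[
 \cL=8n^3(I-P),\qquad \cD(f)=\langle f,\cL f\rangle_\pi,\qquad
 \lambda=8n^3\gamma=4\pi^2+O(n^{-2}).
\]
Under $e^{-\tau\cL}$ each coordinate of a card jumps at rate $n^2$ in
each direction. After division by $n$ it approximates the diffusion with
generator $d^2/d\xi^2$ on $\T=\mathbb R/\mathbb Z$. Call a Lipschitz
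function $A:\T\to\mathbb R$ \emph{$a$-admissible} if
\[
 \Ent_\T(g^2)\le a\int_\T(g')^2+\int_\T Ag^2
 \qquad\text{for all Lipschitz }g\ge0 .
\]
Our main estimate lifts such inequalities to the board.

\begin{theorem}\label{thm:transfer}
There is an absolute $C$ such that the following holds for all
sufficiently large $n$, with $\eps=Cn^{-1/800}$. Let $a>0$. For each
label $i$ let $A_i^{\rm h}$ and $A_i^{\rm v}$ be $a$-admissible, with
Lipschitz constants at most $\Lambda$. Then every probability density
$h$ with respect to $\pi$ satisfies
\[
 (1-\eps)\Ent_\pi(h)\le(a+\eps a+\eps)\,\cD(\sqrt h)
 +\E_\pi\Bigl[h\sum_i\bigl(A_i^{\rm h}(u_i/n)+A_i^{\rm v}(v_i/n)\bigr)\Bigr]
 +\eps\Lambda N .
\]
\end{theorem}

\paragraph{Three choices of potential.}
The zero potential gives the sharp logarithmic Sobolev constant.
Constant potentials give bounds on all moments of the density in the
cutoff window. Potentials built from the heat kernel bound the entropy
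by that of independent cards. The statistic $F$ accounts for all of this
entropy, which identifies the density.

\paragraph{Local equilibrium along a line.}
Cut the board into boxes whose side is a small power of $n$. We show
that rearranging all the boxes that meet a line costs on average
$O(n^{4/5})$ times the energy of a unit rotation. The construction in
\cite{shang} pays for all the columns once for each row, which gives a
factor $n$. We save a power of $n$ by letting many rows share a sparse
set of columns.

\paragraph{From the board to one card.}
By the preceding estimate we may assume that the density is invariant
inside the boxes. The chain rule then bounds its entropy by the
entropies of single cards, conditioned on the labels at most sites.
Invariance lets us move the conditioning away from any given line. The
rotation of that line by $d\approx n^{9/20}$ sites then controls the sum
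of the Fisher informations of the cards with the optimal constant. We
need $d^2\gg n^{4/5}$ to absorb the cost of the boxes, and $d^2\ll n$ to
neglect the interaction of the cards on the line.

\subsection{Organization and notation}\label{subsec:notation}

Section~\ref{sec:mixing} derives the main results from
Theorem~\ref{thm:transfer}, except for the strict inequality in
Theorem~\ref{thm:lsi}, which is proved in Appendix~\ref{sec:strict}.
Section~\ref{sec:local} contains the estimate on boxes, and
Section~\ref{sec:transfer} proves Theorem~\ref{thm:transfer}.

\paragraph{Conventions.}
Throughout, $n$ is sufficiently large, and $c,C$ are positive absolute
constants. Norms and entropies without further indication refer to
$\pi$, and $\KL$ denotes relative entropy. The site $z=(j,y)$ is in
column $j$ and row $y$, and $I_z$ is the label at $z$. Permutations of
sites act by moving the cards and are composed from right to left. For
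$s\in G_n$ put $U_sf(x)=f(s^{-1}x)$ and $e_s(f)=\|f-U_sf\|_2^2$, so that
\begin{equation}\label{eq:triangle}
 e_{s^{-1}}=e_s,\qquad \sqrt{e_{st}}\le\sqrt{e_s}+\sqrt{e_t}.
\end{equation}
The positive unit rotation of a line $\ell$ is $R_\ell$, and
$e_\ell=e_{R_\ell}$. We also write $R_y$ for the rotation of row $y$ and
$C_j$ for that of column $j$. Then $\cD(f)=n^2\sum_\ell e_\ell(f)$.

\paragraph{Two results of Shang.}
The \emph{line group} of $\ell$ is the symmetric group on $\ell$ for
even $n$ and the alternating group for odd $n$. Let $B_\ell$ be the
average over it, and put $D_\ell(h)=\Ent(h)-\Ent(B_\ell h)$. We use the
following two statements, for all $h\ge0$.
\begin{itemize}
\item[(S1)] \cite[Theorem~3.1]{shang} On an $m\times m$ board with
$m\ge3$, let the line groups be all symmetric or all alternating,
regardless of the parity of $m$. Under the uniform law on an orbit of
the group they generate, $\Ent(h)\le C\sum_\ell D_\ell(h)$.
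\item[(S2)] \cite[Theorem~4.1]{shang} For the torus shuffle,
$\sum_\ell D_\ell(h)\le C\cD(\sqrt h)$.
\end{itemize}

\section{Entropy decay and cutoff}\label{sec:mixing}

In this section we assume Theorem~\ref{thm:transfer}. Let $h_0$ be the
density of the point mass at $x_0$. Put $h_\tau=e^{-\tau\cL}h_0$ and
$H(\tau)=\Ent(h_\tau)$. We use the standard inequality
$-H'(\tau)\ge4\cD(\sqrt{h_\tau})$ \cite{dsc}.

\subsection{Hypercontractivity}

The logarithmic Sobolev inequality on the circle \cite{rothaus,weissler}
says that $0$ is $(2\pi^2)^{-1}$-admissible. Since $\cD(|f|)\le\cD(f)$,
Theorem~\ref{thm:transfer} gives
\begin{equation}\label{eq:lsi}
 \Ent(f^2)\le a_n\cD(f),\qquad a_n=\bigl(2+O(\eps)\bigr)/\lambda .
\end{equation}
This is the lower bound on $\alpha(P)$ in Theorem~\ref{thm:lsi}.

\begin{lemma}\label{lem:moments}
For fixed $q<\infty$ and $s\in\mathbb R$, the norms $\|h_\tau\|_q$ are
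bounded uniformly over large $n$ and $\lambda\tau\ge\log n+s$.
\end{lemma}

\begin{proof}
We recall Gross's argument \cite{gross}. Suppose that
$\Ent(f^2)\le a\cD(f)+\beta\|f\|_2^2$ for all $f$. Along the semigroup,
with an exponent $q$ that depends on time,
\[
 \frac d{d\tau}\log\|h_\tau\|_q
 \le\frac{q'\Ent(h_\tau^q)-4(q-1)\cD(h_\tau^{q/2})}{q^2\|h_\tau\|_q^q}.
\]
Taking $q'=4(q-1)/a$ gives
\begin{equation}\label{eq:gross}
 \|h_{\tau+\tau'}\|_q\le e^{\beta(1/p-1/q)}\|h_\tau\|_p
 \qquad\text{if }q-1=(p-1)e^{4\tau'/a}.
\end{equation}

\step{Step 1: A bound at a time of order one.}
If $\int_\T g^2=1$, then
\[
 \Ent_\T(g^2)\le\max g^2-1\le2\int|gg'|\le a\int(g')^2+1/a .
\]
So the constant $1/a$ is $a$-admissible, and Theorem~\ref{thm:transfer}
yields
\[
 \Ent(f^2)\le2a\cD(f)+(4N/a)\|f\|_2^2\qquad(1/\log n\le a\le1).
\]
Let $p_k=1+2^{-k}$ and $k_0=\lceil\log_2\log n\rceil$. Then
$\|h_0\|_{p_{k_0}}\le|G_n|^{2^{-k_0}}\le e^{2N}$. For $k=k_0,\dots,1$,
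pass from $p_k$ to $p_{k-1}$ by \eqref{eq:gross}, using the last display
with $a=2^{-k/2}$. This takes time at most $2^{-k/2}$ and costs a factor
at most $\exp(4N2^{-k/2})$. Hence $\|h_{T_0}\|_2\le e^{CN}$ for an
absolute $T_0$.

\step{Step 2: The window.}
By H\"older's inequality and $\|h_{T_0}\|_1=1$, we have
$\log\|h_{T_0}\|_p\le C(p-1)N$ for $1\le p\le2$. Let
$\lambda\tau=\log n+s$ and $p-1=(q-1)e^{-4(\tau-T_0)/a_n}$. Since
$\eps\log n\to0$, we have $p-1=O_{q,s}(1/N)$. Now \eqref{eq:lsi} and
\eqref{eq:gross} give $\|h_\tau\|_q\le\|h_{T_0}\|_p=O_{q,s}(1)$. The
norm does not increase at later times.
\end{proof}

\subsection{Comparison with independent cards}

Let $p_\tau$ be the density on $\T$ of a centered normal variable of
variance $2\tau$, reduced modulo one. Put
$H_1(\tau)=\int_\T p_\tau\log p_\tau\ge0$.

\begin{lemma}\label{lem:hydro}
For every fixed $T\ge1$, we have $H(T)\le2NH_1(T)+o(N)$.
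\end{lemma}

\begin{proof}
\step{Step 1: The potential.}
The Gaussian logarithmic Sobolev inequality \cite{gross}, applied to
periodic functions, gives $\Ent_{p_\tau}(k^2)\le4\tau\int(k')^2p_\tau$.
Substitute $k=g/\sqrt{p_\tau}$ and integrate by parts. This shows that
\[
 A_\tau=\log p_\tau+4\tau\,(\sqrt{p_\tau})''/\sqrt{p_\tau}
\]
is $4\tau$-admissible. Moreover
\[
 \int A_\tau p_\tau=H_1(\tau)-\tau\int(p_\tau')^2/p_\tau=(\tau H_1)'(\tau).
\]
Termwise differentiation of the Gaussian series gives
$|p_\tau^{(k)}|\le C_{k,T}\tau^{-k}p_\tau$ for $\tau\le T$. Put
$\tau_0=(\log n)^{-2}$. For $\tau_0\le\tau\le T$, the first four
derivatives of $A_\tau$ are therefore $O_T(\log^Cn)$.

\step{Step 2: A differential inequality.}
Apply Theorem~\ref{thm:transfer} to $h_\tau$, with $a=4\tau$ and
\[
 A_i^{\rm h}=A_\tau(\,\cdot-u_i(x_0)/n),\qquad
 A_i^{\rm v}=A_\tau(\,\cdot-v_i(x_0)/n).
\]
The generator of a rescaled coordinate differs from $d^2/d\xi^2$ by at
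most $Cn^{-2}$ times the supremum of the fourth derivative. Both
semigroups commute with derivatives. By Duhamel's formula, each of the
$2N$ potential terms has mean $(\tau H_1)'+O_T(n^{-2}\log^Cn)$. Since
$\cD(\sqrt{h_\tau})\le-H'/4$, we obtain on $[\tau_0,T]$
\[
 (\tau H)'\le2N(\tau H_1)'+\eps H-C_T\eps H'+O_T(\eps N\log^Cn).
\]
Integrate, and use $0\le H\le N\log N$. The error terms and
$\tau_0H(\tau_0)$ are $o(N)$, so $TH(T)\le2NTH_1(T)+o(N)$.
\end{proof}

\subsection{The limit profile}

We need some classical facts on linear statistics. Let
$S(x)=\sum_ic(i,x(i))$, where the real array $c$ has entries $O(1/n)$
and vanishing row and column sums. For a uniform board, $S$ is centered
and $\Var(S)=(N-1)^{-1}\sum c(i,z)^2$. If this variance converges, $S$
is asymptotically normal by Hoeffding's combinatorial central limit
theorem \cite{hoeffding51}. Revealing the cards one by one produces
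martingale increments of size $O(1/n)$, so Azuma's inequality bounds
every exponential moment of $S$. Hence
\begin{equation}\label{eq:laplace}
 \E e^S=e^{\Var(S)/2}+o(1).
\end{equation}
These facts remain true on either parity class, since a transposition
changes $S$ by $O(1/n)$. They apply to linear combinations of the
$F_x$, and the variance formula gives
\begin{equation}\label{eq:cov}
 \E_\pi[F_{x_0}F_x]=\frac{n\,F_{x_0}(x)}{2(N-1)},\qquad F_{x_0}(x_0)=2n .
\end{equation}
In particular $F$ is asymptotically standard normal under $\pi$.

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
\step{Step 1: Continuous time.}
Let $\lambda\tau=\log n+s+o(1)$. By \eqref{eq:lsi},
$H(\tau)\le H(T)e^{-4(\tau-T)/a_n}$ for every fixed $T$. So
Lemma~\ref{lem:hydro} gives
\[
 \limsup_{n\to\infty}H(\tau)\le2e^{-2s}e^{8\pi^2T}H_1(T).
\]
As $T\to\infty$ we have
$p_T(\xi)=1+2e^{-4\pi^2T}\cos2\pi\xi+O(e^{-16\pi^2T})$, and thus
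$e^{8\pi^2T}H_1(T)\to1$. Therefore $\limsup H(\tau)\le\sigma^2/2$.

Since $\cL F=\lambda F$, we have
$\E_\pi[h_\tau F]=2ne^{-\lambda\tau}\to\sigma$. Let $\pi_\sigma$ be the
probability measure proportional to $e^{\sigma F}\pi$. By
\eqref{eq:laplace},
\[
 \KL(h_\tau\pi\,\|\,\pi_\sigma)
 =H(\tau)-\sigma\E_\pi[h_\tau F]+\log\E_\pi e^{\sigma F}
 \le\frac{\sigma^2}2-\sigma^2+\frac{\sigma^2}2+o(1).
\]
Pinsker's inequality shows that $h_\tau-e^{\sigma F-\sigma^2/2}\to0$ in
$L^1$. Both functions are bounded in $L^3$, by Lemma~\ref{lem:moments}
and \eqref{eq:laplace}. So the convergence holds in $L^2$.

\step{Step 2: The nonnegative spectrum in discrete time.}
Let $Q$ be $P$ or $\widetilde P$, and let $t$ be as in the theorem. The
function $k_t=e^{-t(I-Q)}h_0$ equals $h_\tau$ for a time $\tau$ as in
Step~1. With $t'=t-n^3$, Lemma~\ref{lem:moments} gives
$\|k_{t'}\|_2=O_s(1)$. Write $h_0=h^++h^-$ according to the nonnegative
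and the negative eigenvalues of $Q$. For $0\le\theta\le1$,
\[
 |(1-\theta)^t-e^{-t\theta}|\le t\theta^2e^{-(t-1)\theta}
 \le Ctn^{-6}e^{-t'\theta}.
\]
For $\theta>1$ we have $e^{-t\theta}\le e^{-n^3}e^{-t'\theta}$. The
spectral theorem gives $\|Q^th^+-k_t\|_2\to0$. For $Q=P$ we have
$h^-=0$, and the first limit in \eqref{eq:profile} follows.

\step{Step 3: The negative spectrum.}
Let $Q=\widetilde P$, and first let $n$ be odd. The kernel $Q$ is an
average of operators $(U+U^{-1})/2$ with $U^n=I$, so its eigenvalues
$\beta$ are at least $-\cos(\pi/n)$. By transitivity,
$\langle h_0,\varphi(Q)h_0\rangle=\operatorname{Tr}\varphi(Q)$ for every
function $\varphi$. Since $\operatorname{Tr}Q^{2t'+1}\ge0$,
\[
 \sum_{\beta<0}|\beta|^{2t'+1}\le\sum_{\beta>0}\beta^{2t'+1}
 \le\|k_{t'}\|_2^2 .
\]
Hence $\|Q^th^-\|_2^2\le\cos(\pi/n)^{2n^3-1}\|k_{t'}\|_2^2\to0$.

For even $n$, let $\chi(x)$ be the sign of $xx_0^{-1}$. Then
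$\chi h_0=h_0$ and $Q\chi=-\chi Q$, so
$Q^th_0=(1+(-1)^t\chi)Q^th^+$. Relative to the uniform law on the parity
class reached at time $t$, the density of the chain is therefore the
restriction of $Q^th^+$. Step~2 applies to it.

\step{Step 4: Total variation.}
In every case the distance tends to
$\frac12\E|e^{\sigma Z-\sigma^2/2}-1|=2\Phi(\sigma/2)-1$, where $Z$ is
standard normal. The distance is nonincreasing in time, and the limit is
continuous and strictly decreasing in $s$. This gives the expansion of
the mixing time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pointwise}]
Split $t=t_1+t_2$ with $|t_1-t_2|\le1$, and let $\sigma^2=4e^{-s}$.
Along any sequence of boards $x$, reversibility and \eqref{eq:profile}
give
\[
 \frac{P^t(x_0,x)}{\pi(x)}
 =\Bigl\langle\frac{P^{t_1}(x_0,\cdot)}\pi,\frac{P^{t_2}(x,\cdot)}\pi\Bigr\rangle
 =\E_\pi e^{\sigma(F_{x_0}+F_x)-\sigma^2}+o(1).
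\]
Now use \eqref{eq:laplace} and \eqref{eq:cov}. The function $F/n$ takes
values in $[-2,2]$. It equals $2$ at $x_0$, and $-2+o(1)$ at the
translate of $x_0$ by $(\lfloor n/2\rfloor,\lfloor n/2\rfloor)$.
\end{proof}

\subsection{The spectral gap}

\begin{proof}[Proof of the assertion on the gap in Theorem~\ref{thm:lsi}]
Let $\cL$ act on the regular representation of $S_N$, which consists of
one or two isomorphic classes. For $\lambda\tau=\log n$,
Lemma~\ref{lem:moments} gives
$\operatorname{Tr}e^{-2\tau\cL}\le2\|h_\tau\|_2^2\le C$. An eigenvalue
$E$ of $\cL$ on an irreducible representation of dimension $D$ occurs at
least $D$ times, so $DN^{-E/\lambda}\le C$. For $N\ge9$ we have
$D\ge N(N-3)/2$, except for the trivial and standard representations and
their products with the sign \cite{rasala}. Apart from these four cases,
$E\ge(2-o(1))\lambda$.

The standard representation describes one card. There the spectrum of
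$\cL$ lies in $[\lambda,8n^2]$ and contains $\lambda$. For odd $n$,
multiplication by the sign leaves $\cL$ unchanged. For even $n$ it
replaces $\cL$ by $8n^3-\cL$. Thus the least positive eigenvalue of
$\cL$ is $\lambda$.
\end{proof}

\section{Local rearrangements along a line}\label{sec:local}

Put $b=\lfloor n^{1/200}\rfloor$, and divide $\mathbb Z/n\mathbb Z$ into
intervals of length $b$ or $b+1$. A \emph{box} is a product of two of
these intervals. The \emph{band} of a line $\ell$ is the union of the
boxes that meet it. Let $\Pi_\ell$ be the average over the product of
the alternating groups $\Alt(Q)$ of these boxes, and put
$\delta_\ell(f)=\|f-\Pi_\ell f\|_2^2$.

\begin{proposition}\label{loc:main}
For every $f$, we have
$\sum_\ell\delta_\ell(f)\le Cn^{4/5}\sum_\ell e_\ell(f)$.
\end{proposition}

We fix $f$ and omit it from the notation. If $s_1,s_2,\dots$ are
commuting elements of $G_n$, and $k_1,k_2,\dots$ are independent
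symmetric random integers, then
\begin{equation}\label{loc:signs}
 \E\,e_{\prod_is_i^{k_i}}\le\sum_i\E\,e_{s_i^{k_i}} .
\end{equation}
As in \cite{shang}, this follows by simultaneous diagonalization from
$1-\prod t_i\le\sum(1-t_i)$, valid for $t_i\in[-1,1]$.

\subsection{Three-cycles at crossings}

The three-cycle $T_{j,y}$ of \emph{horizontal type} is
$((j-1,y)\ (j,y)\ (j+1,y))$, and that of \emph{vertical type} is
$((j,y-1)\ (j,y)\ (j,y+1))$. A subset of $\mathbb Z/n\mathbb Z$ is
\emph{spaced} if its elements are at mutual distance at least three.

\begin{lemma}\label{loc:cross}
Let $J$ and $Y$ be spaced, and let $(\epsilon_y)_{y\in Y}$ and
$(\epsilon'_j)_{j\in J}$ be independent uniform signs. Let $\Gamma$ be
the product over $J\times Y$ of $T_{j,y}^{\epsilon_y}$ for the
horizontal type, or of $T_{j,y}^{\epsilon'_j}$ for the vertical type.
Then
\[
 \E\,e_\Gamma\le C\Bigl(\sum_{y\in Y}e_{R_y}+\sum_{j\in J}e_{C_j}\Bigr).
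\]
\end{lemma}

\begin{proof}
By symmetry we treat the horizontal type. Put
$W=\prod_YR_y^{\epsilon_y}$ and $Z=\prod_JC_j^{\epsilon_j'}$. At a
crossing $o=(j,y)$ in $J\times Y$, write
\[
 l=(j-\epsilon_y,y),\qquad r=(j+\epsilon_y,y),\qquad c=(j,y-\epsilon_j').
\]
The quadruples $\{o,l,r,c\}$ are disjoint. Let $\vartheta$ be the
product of the transpositions $(o\ c)$ over all crossings. It agrees
with $Z^{-1}$ on the rows of $Y$, so $Z^{-1}WZ=\vartheta W\vartheta$.
Since $W$ fixes every $c$,
\[
 W^{-1}Z^{-1}WZ=\prod(l\ c)(o\ c),\qquad
 WZ^{-1}W^{-1}Z=\prod(r\ c)(o\ c).
\]
The inverse of the first permutation times the second is
$\prod(l\ o)(r\ o)=\Gamma$. So $\Gamma$ is a word of length eight in
$W^{\pm1}$ and $Z^{\pm1}$. Apply \eqref{eq:triangle} and
\eqref{loc:signs}.
\end{proof}

\subsection{Sharing columns between rows}

Cut $\mathbb Z/n\mathbb Z$ into two arcs of at most $\lceil n/2\rceil$
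points, and each arc into three progressions of step three. Fix one of
these six progressions $J_*$ and one of the two types. The \emph{layer
group} of row $y$ is the abelian group generated by the $T_{j,y}$ with
$j\in J_*$. Let $\omega_y$ be the squared distance from $f$ to its
average over this group.

\begin{lemma}\label{loc:layer}
We have $\sum_y\omega_y\le Cn^{3/4}\sum_\ell e_\ell$.
\end{lemma}

\begin{proof}
\step{Step 1: A cheap random permutation.}
Put $m=\lceil n^{1/4}\rceil$, and let $Y$ be a spaced set of at most $m$
rows. Extend $J_*$ at both ends by $m$ terms to get $J_1$, and by $2m$
terms to get $J_2$. The set $J_2$ is still spaced. Divide $J_1$ into $m$
progressions of step $3m$. One of them, $J$, satisfies
$\sum_{j\in J}e_{C_j}\le m^{-1}\sum_je_{C_j}$.

Make the following independent choices: signs for all elements of $J$
and $Y$; uniform subsets $J'\subseteq J$ and $Y'\subseteq Y$; and uniform
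integers $k_y\in[-m,m]$ for $y\in Y$. Let $\Gamma$ be the permutation of
Lemma~\ref{loc:cross} for $J'$ and $Y'$. Put
\[
 S=\prod_{y\in Y}(R_{y-1}R_yR_{y+1})^{3k_y},\qquad
 \Gamma'=S\Gamma S^{-1}=\prod_{j\in J',\,y\in Y'}T_{j+3k_y,y}^{\pm1}.
\]
Lemma~\ref{loc:cross}, \eqref{eq:triangle} and \eqref{loc:signs} give
\begin{equation}\label{loc:upper}
 \E\,e_{\Gamma'}\le Cm^2\sum_{y\in Y}(e_{R_{y-1}}+e_{R_y}+e_{R_{y+1}})
 +\frac Cm\sum_je_{C_j}.
\end{equation}

\step{Step 2: It detects each row.}
The cycles $T_{j,y}$ with $(j,y)\in J_2\times Y$ are disjoint, and
$\Gamma'$ lies in the group they generate. Decompose the complexification
of $L^2(\pi)$ under this group. We get $f=\sum_Mf_M$, where the character
$M$ is an array over $\mathbb F_3$ indexed by $J_2\times Y$. Let $\nu(M)$
be the number of $y$ such that $M_{j,y}\ne0$ for some $j\in J_*$. Then
\[
 \sum_{y\in Y}\omega_y=\sum_M\nu(M)\|f_M\|_2^2 .
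\]
A given $j\in J_*$ belongs to $J+3k_y$ with probability at least
$1/(2m+1)$. The $k_y$ are independent and $\nu(M)\le m$. So the array
$(M_{j+3k_y,y})_{j\in J,\,y\in Y}$ is nonzero with probability at least
$c\nu(M)/m$.

Condition on this event, on the $k_y$ and on the signs. The signed sum
of the array over $J'\times Y'$ is nonzero in $\mathbb F_3$ with
probability at least $1/4$. Indeed, a nonzero linear form is nonzero on
at least half of the vectors with entries $0$ and $1$, and we apply this
once to $J'$ and once to $Y'$. When the sum is nonzero, $\Gamma'$
multiplies $f_M$ by a primitive cube root of unity. By orthogonality,
\[
 \E\,e_{\Gamma'}\ge\frac cm\sum_{y\in Y}\omega_y .
\]

\step{Step 3: Summation.}
Combine this with \eqref{loc:upper}, and sum over a partition of the
rows into $O(n/m)$ such sets $Y$. The result is
$\sum_y\omega_y\le C(m^3+n/m)\sum_\ell e_\ell$.
\end{proof}

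\begin{proof}[Proof of Proposition~\ref{loc:main}]
By symmetry it suffices to sum over the rows. Order the sites of a box
$Q$ along a path that traverses its rows in alternating directions.
Moving the cards to their destinations one at a time writes any element
of $\Alt(Q)$ as a product of at most $|Q|^2$ three-cycles on consecutive
sites of the path. Each such triple lies in a $3\times3$ square inside
$Q$. The alternating group of this square is generated by the
three-cycles on its rows and columns \cite[Lemma~1.2]{shang}. So every
element of $\Alt(Q)$ is a word of length at most $Cb^4$ in the cycles
$T_{j,y}^{\pm1}$ supported in $Q$.

Take such a word in each box of a horizontal band, and apply the words
in parallel. Each parallel step is a product of one element from each of
the at most $12(b+1)$ layer groups of the rows of the band, over both
types and all six progressions. An element of a layer group has energy
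at most $4\omega_y$. Let $\Omega$ be the sum of the $\omega_y$ over all
these layer groups. By \eqref{eq:triangle} and the Cauchy--Schwarz
inequality, every $s\in\prod_Q\Alt(Q)$ has $e_s\le Cb^9\Omega$. For a
row $\ell$ of the band, $\delta_\ell$ is half the mean of $e_s$. Summing
over rows and using Lemma~\ref{loc:layer}, we get the bound
$Cb^{10}n^{3/4}\sum_\ell e_\ell$. Finally $b^{10}\le n^{1/20}$.
\end{proof}

\section{Reduction to single cards}\label{sec:transfer}

We now prove Theorem~\ref{thm:transfer}. Fix a density $h$, and put
$f=\sqrt h$ and $\cD=\cD(f)$. Let $\bar h$ be the average of $h$ over
the product of the groups $\Alt(Q)$ of all boxes, and put
$\bar f=\sqrt{\bar h}$. Define
\[
 d=\lfloor n^{9/20}\rfloor,\qquad
 \bar e_\ell=\max_{|k|\le d}e_{R_\ell^k}(\bar f).
\]

\subsection{Averaging over boxes}

\begin{lemma}\label{tr:perturb}
Let $g_1,g_2\ge0$ be bounded functions on a probability space, and
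suppose that $g_1^2\le M\|g_1\|_2^2$ with $M\ge2$. Then
\[
 \Ent(g_1^2)^{1/2}\le\Ent(g_2^2)^{1/2}+C(\log M)^{1/2}\|g_1-g_2\|_2 .
\]
\end{lemma}

\begin{proof}
If $\|g_1\|_2\ge2\|g_2\|_2$, then
$\Ent(g_1^2)\le\|g_1\|_2^2\log M\le4\|g_1-g_2\|_2^2\log M$. Otherwise
normalize $\|g_2\|_2=1$, so that $g_1\le2\sqrt M$. Put
\[
 \Theta(t)=\operatorname{sgn}(t-1)\,(t^2\log t^2-t^2+1)^{1/2}.
\]
Then $\Ent(g_1^2)\le\|\Theta(g_1)\|_2^2$ and
$\Ent(g_2^2)=\|\Theta(g_2)\|_2^2$. The derivative
$\Theta'(t)=2t\log t/\Theta(t)$ is positive and at most
$C(\log M)^{1/2}$ on $(0,2\sqrt M]$. Truncating $g_2$ at $2\sqrt M$
increases neither $|\Theta(g_2)|$ nor $|g_1-g_2|$. The triangle
inequality completes the proof.
\end{proof}

\begin{lemma}\label{tr:boxes}
The averaged density satisfies:
\begin{enumerate}
\item[(i)] $\Ent(h)-\Ent(\bar h)\le Cn^{-1/6}\cD$;
\item[(ii)] $\sum_\ell D_\ell(\bar h)\le C\cD$;
\item[(iii)] $(n/d)^2\sum_\ell\bar e_\ell\le(1+Cn^{-1/20})\cD$.
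\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta_\ell=\delta_\ell(f)$. Proposition~\ref{loc:main} says that
$\sum_\ell\delta_\ell\le Cn^{-6/5}\cD$.

\step{Part (i).}
By tensorization, the loss of entropy is at most the sum over horizontal
bands of $\Ent(h)-\Ent(\Pi_\ell h)$, with one row $\ell$ from each band.
An orbit of the group of a band has at most $\exp(Cnb\log n)$ elements.
Apply Lemma~\ref{tr:perturb} on each orbit, with $g_1=f$ and the
constant function $g_2=\Pi_\ell f$. The loss for the band is at most
$Cnb\,\delta_\ell\log n$. Each band has at least $b$ rows, so the total
is at most $Cn\log n\sum_\ell\delta_\ell$.

\step{Parts (ii) and (iii).}
The functionals $h\mapsto D_\ell(h)$ and
$h\mapsto e_{R_\ell^k}(\sqrt h)$ are convex. They are invariant under
even permutations of the sites outside the band of $\ell$. Their values
at $\bar h$ are therefore at most their values at $\Pi_\ell h$. Since
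$\sqrt{\Pi_\ell h}\ge\Pi_\ell f\ge0$,
\[
 \|f-\sqrt{\Pi_\ell h}\|_2^2
 =2-2\langle\Pi_\ell f,\sqrt{\Pi_\ell h}\rangle
 \le2-2\|\Pi_\ell f\|_2^2=2\delta_\ell .
\]
Lemma~\ref{tr:perturb}, on each orbit of the line group, gives
$D_\ell(\bar h)\le2D_\ell(h)+Cn\delta_\ell\log n$. With (S2) this proves
(ii). Also $\sqrt{\bar e_\ell}\le d\sqrt{e_\ell(f)}+2\sqrt{2\delta_\ell}$.
Minkowski's inequality now gives (iii), because
$n^{2/5}/d\le Cn^{-1/20}$.
\end{proof}

\subsection{The chain rule}

From now on the board has law $\bar h\pi$, and $\E$ refers to this law.
Choose $k=\lceil b^{3/4}\rceil$ points in each of the intervals that
define the boxes. Let $X$ be the set of chosen points, and put
$V_0=X\times X$ and $V_1=V\setminus V_0$. By averaging over the choice
of $X$ and using Lemma~\ref{tr:boxes}(ii), we can arrange that
\begin{equation}\label{tr:sparse}
 \sum_{\ell:\ \ell\cap V_0\ne\emptyset}D_\ell(\bar h)
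 \le\frac kb\sum_\ell D_\ell(\bar h)\le Cb^{-1/4}\cD .
\end{equation}

Let $\cF$ be generated by the labels on $V_1$. By invariance under
$\Alt(Q\cap V_0)$, all the sites of $Q\cap V_0$ have the same
conditional law of their label given $\cF$. Call this law $\rho_Q$. For
\emph{every} site $z\in Q$ put $\rho_i(z)=\rho_Q(i)$. Then
$\sum_i\rho_i(z)=1$, and $\E\rho_i(z)$ is the probability that $I_z=i$.
Define
\[
 \mathsf K_\ell=n\,\E\sum_i\Ent_\ell(\rho_i),
\]
where $\Ent_\ell$ is the entropy under the uniform law on the sites of
$\ell$.

\begin{lemma}\label{tr:chain}
We have
$\Ent(\bar h)\le Cb^{-1/4}\cD+(1+Cb^{-1/2}\log n)\sum_\ell\mathsf K_\ell$.
\end{lemma}

\begin{proof}
\step{Step 1: The sites of $V_0$.}
The entropy of $\bar h$ is the relative entropy $H_{V_1}$ of the labels
on $V_1$ plus the conditional entropy given $\cF$. Given $\cF$, the law
$\pi$ is uniform on the arrangements of the square board $V_0$, or on
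those of one parity. Apply (S1) to this board. Its line groups are
subgroups of the line groups of $V$, so their entropy losses are
smaller. By \eqref{tr:sparse} the conditional entropy is at most
$Cb^{-1/4}\cD$.

\step{Step 2: The sites of $V_1$.}
Reveal the labels on $V_1$ in an independent, uniformly random order of
the sites. Consider the moment when $m$ sites of $V_1$ remain, and let
$B$ be the set already revealed. Put $m_Q=|Q\setminus B|\ge k^2$. By
invariance, all the sites of $Q\setminus B$ have the same conditional
law $\rho_Q^B$ of their label. It is the conditional expectation of
$\rho_Q$ given the labels on $B$.

Under $\pi$ the next label is uniform among the unused labels. This
uniform law equals $\hat\rho^B=\sum_Qm_Q\rho_Q^B/\sum_Qm_Q$, because
each unused label occupies exactly one site outside $B$. Given $B$, the
term of the chain rule for this step is thus at most
\[
 \frac1m\,\E\sum_Qm_Q\KL(\rho_Q^B\,\|\,\hat\rho^B).
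\]
The mixture $\hat\rho^B$ minimizes this sum over the second argument. We
may therefore replace it by $N^{-1}\sum_Q|Q|\rho_Q^B$. By joint
convexity of relative entropy, the term is at most
\[
 \frac{\mathsf K}m\max_Q\frac{m_Q}{|Q|},\qquad
 \mathsf K=\E\sum_Q|Q|\KL\Bigl(\rho_Q\,\Big\|\,\frac1N\sum_{Q'}|Q'|\rho_{Q'}\Bigr).
\]

The variable $m_Q-k^2$ is hypergeometric. By Hoeffding's inequality
\cite{hoeffding63}, it exceeds $|Q|m/|V_1|+t$ with probability at most
$e^{-2t^2/|Q|}$. Take $t=2|Q|\sqrt{\log n}/b$ and a union bound over the
boxes. The mean of $\max_Qm_Q/|Q|$ over $B$ is at most
$m/|V_1|+Cb^{-1/2}$. Summing over $1\le m\le|V_1|$ gives
$H_{V_1}\le(1+Cb^{-1/2}\log n)\mathsf K$.

Finally, $\mathsf K=N\,\E\sum_i\Ent_V(\rho_i)$. Tensorization over the
two coordinates of $V$ gives $\mathsf K\le\sum_\ell\mathsf K_\ell$.
\end{proof}

\subsection{The estimate on one line}

Fix a row $\ell$, with index $y$, and write $\bar e=\bar e_\ell$. Choose
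a set $Y\ni y$ of $K=\lfloor\sqrt b/2\rfloor$ rows in its band. Since
$K(b+1)\le k^2$, some element of $\prod_Q\Alt(Q)$ maps $V_0$ onto a set
that contains all the rows of $Y$. Replacing $V_0$ by this image does
not change the joint law of the $\rho_Q$, because $\bar h$ is invariant.
In this subsection we may therefore assume that \emph{$\cF$ involves no
site in the rows of $Y$}. Then $\rho_i(j,y)$ is the conditional
probability that $I_{(j,y')}=i$, for each $y'\in Y$.

Regard $\rho_i$ as the step function
$\xi\mapsto\rho_i(\lfloor\xi\rfloor,y)$ on $\mathbb R/n\mathbb Z$. For a
family $\phi=(\phi_i)$ of bounded $\cF$-measurable functions on this
circle, write
\[
 \av{\phi}=\E\sum_i\int_0^n\phi_i(\xi)\,d\xi,\qquad
 \nabla\phi(\xi)=\phi(\xi+d)-\phi(\xi).
\]
Operations on families are performed label by label. Note that
$\av\rho=n$.

\begin{lemma}\label{tr:test}
For every such family $\phi$,
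\begin{equation}\label{tr:master}
 \Bigl(1-\frac1K\Bigr)\bigl|\av{\rho\nabla\phi}\bigr|
 \le\sqrt{\bar e}\,\Bigl(2\av{\rho\phi^2}^{1/2}
 +\sqrt n\,\av{\rho(\nabla\phi)^2}^{1/2}\Bigr).
\end{equation}
Moreover, for every integer $0\le t\le d$,
\begin{equation}\label{tr:crude}
 \av{(\sqrt\rho-\sqrt{\rho(\cdot-t)})^2}\le n\bar e .
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{tr:master} with sums over $j\in\mathbb Z/n\mathbb Z$ in
place of the integrals. The stated form follows by applying this to
$\phi(\cdot+\theta)$ and averaging over $\theta\in[0,1)$, with Jensen's
inequality. Put
\[
 w=\sum_j\Bigl[\phi_{I_{(j,y)}}(j)-\frac1K\sum_{y'\in Y}\phi_{I_{(j,y')}}(j)\Bigr],
 \qquad
 \Sigma=\sum_j(\nabla\phi)_{I_{(j,y)}}(j).
\]
The law of the board and the family $\phi$ are invariant under each
group $\Alt(\{j\}\times Y)$. On an orbit of the product of these groups,
the summands of $w$ are independent and centered. Therefore
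\[
 \E w=0,\qquad \E w^2\le\av{\rho\phi^2}.
\]
Also $\E\Sigma=\av{\rho\nabla\phi}$, and the Cauchy--Schwarz inequality
gives $\E\Sigma^2\le n\av{\rho(\nabla\phi)^2}$.

The rotation $s=R_y^d$ does not change $\phi$, so
$w(sx)=w(x)+(1-1/K)\Sigma(x)$. Hence
\begin{align*}
 (1-1/K)\,|\E\Sigma|
 &=\bigl|\E_\pi\bigl[w\bigl((U_s\bar f)^2-\bar f^{\,2}\bigr)\bigr]\bigr|
 \le\sqrt{\bar e}\,\bigl(\|wU_s\bar f\|_2+\|w\bar f\|_2\bigr)\\
 &\le\sqrt{\bar e}\,\bigl(2(\E w^2)^{1/2}+(\E\Sigma^2)^{1/2}\bigr).
\end{align*}
This is \eqref{tr:master}.

For \eqref{tr:crude}, observe that $e_{R_y^t}(\bar f)$ is the squared
Hellinger distance between $\bar h\pi$ and its image under $R_y^t$. This
distance can only decrease if we keep just $\cF$ and the label at
$(j,y)$. The two laws agree on $\cF$, so
$\E\sum_i(\sqrt{\rho_i(j)}-\sqrt{\rho_i(j-t)})^2\le\bar e$. Sum over
$j$.
\end{proof}

The last term of \eqref{tr:master} is small for test functions that vary
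on a scale much larger than $d\sqrt n$. We therefore smooth $\rho$ at
the scale $r=n^{39/40}$. Consider the probability kernels on $\mathbb R$
\[
 \kappa(\xi)=\frac1{2r}e^{-|\xi|/r},\qquad \upsilon=\frac1d\mathbf 1_{[0,d]},
\]
and put
\[
 \rho^{(1)}=\kappa*\rho,\qquad\rho^{(2)}=\upsilon*\rho,\qquad
 g=(\upsilon*\kappa*\rho)^{1/2}.
\]
If $\rho_i$ vanishes identically, all the functions with index $i$ below
are set to zero. Otherwise $g_i$ is positive and Lipschitz. Since
$\kappa(\xi+\theta)\le e^{|\theta|/r}\kappa(\xi)$, we have
$\rho^{(1)}\le e^{d/r}g^2$.

\begin{lemma}\label{tr:smooth}
The smoothed family satisfies
\[
 \av{(g')^2}\le(1+Cb^{-1/2})\,\bar e/d^2,\qquad
 \av{(\sqrt\rho-g)^2}\le C(r/d)^2\,\bar e .
\]
\end{lemma}

\begin{proof}
\step{Step 1: Fisher information.}
Put $\psi=\rho^{(1)}(\cdot-d)/\rho^{(1)}-1$ and
$J=\av{\rho^{(1)}\psi^2}$. Take $\phi=\kappa*\psi$ in \eqref{tr:master}.
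Since $\kappa$ is symmetric,
$\av{\rho\nabla\phi}=\av{\rho^{(1)}\nabla\psi}=J$. Jensen's inequality
gives $\av{\rho\phi^2}\le J$. Also
$|\nabla\phi|\le(2d/r)\,\kappa*|\psi|$, so
$\av{\rho(\nabla\phi)^2}\le(2d/r)^2J$. Thus
\[
 (1-1/K)\sqrt J\le2\sqrt{\bar e}\,(1+d\sqrt n/r),
 \qquad d\sqrt n/r\le n^{-1/40}.
\]
Since $(g^2)'=-\psi\rho^{(1)}/d$, we have
$\av{(g')^2}\le e^{d/r}J/(4d^2)$. The first assertion follows.

\step{Step 2: The error of smoothing.}
This time put
\[
 \psi=\frac{\rho^{(2)}-g^2}{\rho^{(2)}+g^2},\qquad
 J=\av{(\rho^{(2)}+g^2)\psi^2},\qquad
 \phi=\frac rd\,(\kappa\operatorname{sgn})*\psi .
\]
The distributional derivative of $r\kappa\operatorname{sgn}$ is the unit
mass at zero minus $\kappa$. Hence
\[
 \nabla\phi(\xi)=\frac1d\int_0^d(\psi-\kappa*\psi)(\xi+\theta)\,d\theta,
 \qquad
 \av{\rho\nabla\phi}=\av{(\rho^{(2)}-g^2)\psi}=J .
\]
By Jensen's inequality,
\begin{gather*}
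 \av{\rho\phi^2}\le(r/d)^2\av{\rho^{(1)}\psi^2}\le2(r/d)^2J,\\
 \av{\rho(\nabla\phi)^2}\le2\av{\rho^{(2)}\psi^2}+2\av{g^2\psi^2}=2J .
\end{gather*}
So \eqref{tr:master} gives $J\le C((r/d)^2+n)\bar e$. We have
$\av{(\sqrt{\rho^{(2)}}-g)^2}\le J$. Convexity of the squared Hellinger
distance and \eqref{tr:crude} give
$\av{(\sqrt\rho-\sqrt{\rho^{(2)}})^2}\le n\bar e$. Since $n\le(r/d)^2$,
the second assertion follows.
\end{proof}

\subsection{Proof of the transfer theorem}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Put $\eta=b^{-1/2}$ and fix a row $\ell$ with index $y$. Each $\rho_i$
is at most $n$ times its mean on the circle. Apply
Lemma~\ref{tr:perturb} to $\sqrt{\rho_i}$ and $g_i$, and then apply the
admissibility of $A_i^{\rm h}$ to $\xi\mapsto g_i(n\xi)$. This gives
\[
 (1-\eta)\mathsf K_\ell\le an^2\av{(g')^2}+\av{A^{\rm h}(\cdot/n)g^2}
 +C\eta^{-1}\log n\,\av{(\sqrt\rho-g)^2}.
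\]
Smoothing moves the total mass $n$ by a mean distance at most $Cr$. The
middle term is therefore within $C\Lambda r$ of
$\E\sum_jA^{\rm h}_{I_{(j,y)}}(j/n)$. Use Lemma~\ref{tr:smooth} for the
other two terms. Since $\eta^{-1}(r/n)^2\log n\le\eta$ and
$r\le\eta n$,
\[
 (1-\eta)\mathsf K_\ell\le(a+C\eta a+C\eta)\frac{n^2}{d^2}\,\bar e_\ell
 +\E\sum_jA^{\rm h}_{I_{(j,y)}}(j/n)+C\eta\Lambda n .
\]

The same bound holds for columns, with $A^{\rm v}$. Sum over all lines
and use Lemma~\ref{tr:boxes}(iii):
\[
 (1-\eta)\sum_\ell\mathsf K_\ell\le(a+C\eta a+C\eta)\cD
 +\E\sum_i\bigl(A_i^{\rm h}(u_i/n)+A_i^{\rm v}(v_i/n)\bigr)+C\eta\Lambda N .
\]
Averaging over the boxes changes each coordinate by at most $b$. So
replacing $\bar h\pi$ by $h\pi$ in the expectation costs at most
$2\Lambda Nb/n$. Finally, Lemmas~\ref{tr:boxes}(i) and~\ref{tr:chain}
give
\[
 \Ent(h)\le Cb^{-1/4}\cD+(1+Cb^{-1/4})\sum_\ell\mathsf K_\ell .
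\]
Since $b^{-1/4}\le2n^{-1/800}$, the theorem follows.
\end{proof}

\appendix
\section{Strict inequality for the logarithmic Sobolev constant}\label{sec:strict}

We prove that $\alpha(P)<\gamma/2$ for large $n$. As in the classical
argument of Rothaus \cite{rothaus}, we expand around the constant
function, here to fourth order. The notation is local to this appendix,
and $\E=\E_\pi$.

\step{Step 1: An eigenfunction.}
Let $\omega=e^{2\pi{\rm i}/n}$, and let $c_i$ be proportional to
$\cos(2\pi u_i(x_0)/n)$. Put $\zeta_y=\sum_jc_{I_{(j,y)}}\omega^j$ and
$\zeta=\sum_y\zeta_y$, normalized by $\E|\zeta|^2=1$. The rotation $R_y$
multiplies $\zeta_y$ by $\omega$ and fixes the other $\zeta_{y'}$.
Column rotations fix $\zeta$. Hence $\cL\zeta=\lambda\zeta$. Moreover, a
monomial of degree at most four in the $\zeta_y$ and $\bar\zeta_y$ has
mean zero unless it has equal degrees in $\zeta_y$ and $\bar\zeta_y$ for
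each $y$. In particular $\E|\zeta_y|^2=1/n$. Put
\[
 g=\sqrt2\operatorname{Re}\zeta,\qquad q_1=|\zeta|^2-1,\qquad
 q_2=\operatorname{Re}\zeta^2 .
\]
Then $\E g^2=1$, $\E g^3=0$ and $g^2=1+q_1+q_2$. The horizontal
translation of the board commutes with $\cL$ and multiplies $\zeta$ by
$\omega$. It follows that $1,g,q_1,q_2$ are orthogonal, both in
$L^2(\pi)$ and for the form $\cD$.

\step{Step 2: Fourth moments.}
Let $(a_i)$ and $(\phi_z)$ be real vectors with sum zero and unit sum of
squares. Put $\beta=\sum a_i^4$, $\beta'=\sum\phi_z^4$ and
$S=\sum_za_{I_z}\phi_z$. Sorting the terms by which indices coincide
gives $\E S^2=1/(N-1)$ and
\[
 \E S^4=\frac{\beta\beta'}N
 +\frac{4\beta\beta'+3(1-\beta)(1-\beta')}{N(N-1)}
 +\frac{(1-2\beta)(1-2\beta')}{N(N-1)(N-2)}\Bigl(6+\frac9{N-3}\Bigr).
\]
For $\operatorname{Re}\zeta$ we have $\beta=\beta'=3/(2N)$. For
$\operatorname{Re}\zeta_y$ we have $\beta=3/(2N)$ and $\beta'=3/(2n)$.
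Since $\E(\operatorname{Re}\zeta_y)^4=\frac38\E|\zeta_y|^4$, we obtain
\[
 \kappa:=\E g^4-3=-\frac{15}{4N}+O(N^{-2}),\qquad
 \E|\zeta_y|^4=\frac{2+o(1)}{n^2}.
\]

\step{Step 3: Energies.}
Put $M_k=\|q_k\|_2^2$ and $Y_k=\cD(q_k)/\lambda-2M_k$. Then
$M_1+M_2=2+\kappa$. The inequality
$(s^2-t^2)^2\le\frac43(s^3-t^3)(s-t)$ gives
$\cD(g^2)\le\frac43\langle g^3,\cL g\rangle=\frac43\lambda(3+\kappa)$.
Therefore $Y_1+Y_2\le-\frac23\kappa$. Next,
\[
 \cL(\zeta^2)=2\zeta\cL\zeta-n^2\sum_y\sum_\pm(\omega^{\pm1}-1)^2\zeta_y^2
 =2\lambda\zeta^2+2\lambda\cos\frac{2\pi}n\sum_y\zeta_y^2 .
\]
Since $\E[\bar\zeta^{\,2}\zeta_y^2]=\E|\zeta_y|^4$, this gives
$Y_2=\cos(2\pi/n)\sum_y\E|\zeta_y|^4=(2+o(1))/n$.

\step{Step 4: The expansion.}
Let $\eta_1=2/n$, $\eta_2=-2/n$ and $w=\frac12\sum_k(1+\eta_k)q_k$. Take
$f=1+\theta g+\theta^2w$. For small centered $u$,
\[
 \Ent((1+u)^2)=2\E u^2+\tfrac23\E u^3-\tfrac16\E u^4-\tfrac12(\E u^2)^2
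 +O(\|u\|_\infty^5).
\]
So for fixed $n$, as $\theta\to0$, we have
$\cD(f)/\lambda-\frac12\Ent(f^2)=\frac14\Delta\theta^4+O(\theta^5)$,
where
\begin{align*}
 \Delta&=4\bigl(\cD(w)/\lambda-\|w\|_2^2-\langle g^2,w\rangle\bigr)
 +\tfrac13\E g^4+1\\
 &=\sum_k\bigl[(\eta_k^2-1)M_k+(1+\eta_k)^2Y_k\bigr]+2+\frac\kappa3\\
 &=\frac4N(2+\kappa)-\frac23\kappa+\Bigl(1+\frac2n\Bigr)^2(Y_1+Y_2)-\frac8nY_2
 \le\frac{8+5-16+o(1)}N .
\end{align*}
Thus $\Delta<0$ for large $n$. For small $\theta\ne0$ we get
$\cD(f)<\frac\lambda2\Ent(f^2)$, that is, $\alpha(P)<\gamma/2$. This
completes the proof of Theorem~\ref{thm:lsi}.\qed

\end{document}
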